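\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sin}{\Sigma_{\mathrm{in}}}
\newcommand{\Sout}{\Sigma_{\mathrm{out}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Negatively curved surfaces with cylindrical ends]{Resolvent estimates and wave asymptotics for negatively curved surfaces with infinite cylindrical ends}
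\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a polynomial high energy bound for the cut-off resolvent on every surface with infinite cylindrical ends which is negatively curved away from the ends and rotationally symmetric where it joins them. Such a surface is a model for a chaotic quantum dot. Its leads may be arbitrarily narrow, no pressure condition is needed, and the exponent in the bound is an absolute constant. It follows that there are only finitely many embedded eigenvalues and resonances, and that waves have asymptotic expansions as $t\to\infty$.

Earlier bounds for cylindrical ends require the manifold to be widest at infinity. Here it narrows, and the trapped set accumulates on the ends and is neither uniformly hyperbolic nor porous. We blow up a hypothetical quasimode at a wave packet selected by a maximum principle, and show that the limit contradicts Beurling's gap theorem.
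\end{abstract}
\maketitle

\section{Introduction}

The rate at which high frequency waves leave a bounded region is governed by the geodesics that stay there. If a manifold is Euclidean or hyperbolic near infinity, these form a compact set. For such surfaces the effect of chaotic trapping is now well understood: a hyperbolic trapped set, however thick, gives a resolvent which is polynomially bounded near the spectrum.

Much less is known when infinity is a union of half cylinders. Each eigenvalue of the cross section is then a threshold, and there may be infinitely many eigenvalues embedded in the continuous spectrum. Christiansen and Datchev \cite{CD2} showed that waves nevertheless have asymptotic expansions, provided that the cut-off resolvent is polynomially bounded at high energy. This leaves the problem of deciding which geometries satisfy such a bound. In all the examples known to us the manifold opens out toward its ends, so that geodesics which come near an end are pushed into it.

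One of the main physical motivations, a quantum dot attached to leads, has the opposite shape. The leads are narrower than the dot, and they turn back many of the geodesics that approach them. Our main result is that chaos in the dot is enough to overcome this. We begin with an elementary example showing what has to be overcome.

\subsection{A cylinder with a bulge}\label{s:bulge}
Let $X=\R_r\times(\R/2\pi\mathbb Z)_y$ and $g=(1+V(r))(dr^2+dy^2)$, where $0\le V\in C_c^\infty(\R)$. The function $w(r)e^{ijy}$ is annihilated by $-\Delta-\lambda^2$ when
\[
-w''+j^2w=\lambda^2(1+V)w .
\]
If $V\equiv0$, the constant solutions give a threshold resonance at every integer $\lambda$. If $V\not\equiv0$, the variational principle gives for each $j\ge1$ an $L^2$ solution with $j^2/(1+\max V)\le\lambda^2<j^2$, so there are infinitely many embedded eigenvalues; compare \cite{CZ,Pa}. The reason is that a wave with angular frequency $j>\lambda$ cannot propagate in the ends. It is totally reflected, and since $j$ is conserved it is reflected forever.

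The ends of the surfaces we study reflect the same waves. The difference is that the angular frequency is not conserved across the interior.

\subsection{The resolvent estimate}
Let $(X,g)$ be a smooth connected surface without boundary which is the union of a compact part $X_0$ and of ends $(0,\infty)_r\times Y_y$. Here $Y$ is a nonempty finite union of circles, and $g=dr^2+dy^2$ on the ends. We make two assumptions.
\begin{enumerate}
\item[(A1)] The Gauss curvature $K$ is negative in the interior of $X_0$.
\item[(A2)] The metric is rotationally symmetric near each component of $\partial X_0$. That is, the coordinates on each end extend to some $r>-r_0$, $r_0>0$, with
\begin{equation}\label{e:collar}
g=(1+V(r))(dr^2+dy^2),\qquad V(r)=0\ \text{ for } r\ge0 .
\end{equation}
\end{enumerate}
The function $V$ may depend on the end. We make no assumption on how it vanishes at $r=0$, beyond smoothness.

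For an example, take any noncompact hyperbolic surface of finite area. In a cusp the metric is $t^{-2}(dt^2+dy^2)$. Beyond any chosen height, replace $-2\log t$ by a smooth function which is strictly convex until it becomes constant. The result satisfies (A1) and (A2). As the height increases the leads become arbitrarily narrow, and the dimension of the trapped set in $X_0$ approaches that of the unit tangent bundle.

Let $R(\lambda)=(-\Delta-\lambda^2)^{-1}$ for $\Im\lambda>0$. For $\chi\in C_c^\infty(X)$, the operator $\chi R(\lambda)\chi$ continues meromorphically to a Riemann surface branched at the thresholds \cite[Section 2.2]{CD2}. For real $\lambda$ we mean its value on the boundary of the physical space.

\begin{thm}\label{t:res}
There is an absolute constant $N_0$ with the following property. If $X$ satisfies \emph{(A1)} and \emph{(A2)}, then there is $\lambda_0>0$ such that for each $\chi\in C_c^\infty(X)$ we have
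\begin{equation}\label{e:main}
\|\chi R(\lambda)\chi\|_{L^2(X)\to L^2(X)}\le C|\lambda|^{N_0},\qquad \lambda\in\R,\ |\lambda|\ge\lambda_0 .
\end{equation}
In particular, $-\Delta$ has only finitely many eigenvalues and threshold resonances.
\end{thm}

\begin{rmk}
The flat cylinder shows that (A1) cannot be weakened to $K\le0$. The bulge in Section \ref{s:bulge} can have exactly the same ends as a surface in the theorem, so no condition near these ends alone would suffice. The value of $N_0$ given by our proof is large and we have not computed it. It cannot be negative, because of the closed geodesics in the ends \cite[Section 1.1]{CD1}. We have not tried to remove (A2).
\end{rmk}

\begin{rmk}
If $X$ is the double of a surface with geodesic boundary, then restricting to odd or even functions gives \eqref{e:main} for the Dirichlet or Neumann Laplacian on that waveguide.
\end{rmk}

\subsection{Wave asymptotics}
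Let $0<\nu_1<\nu_2<\cdots$ be the square roots of the distinct positive eigenvalues of $-\Delta_Y$. Consider
\[
(\partial_t^2-\Delta)u=0,\qquad u(0)=f_1,\quad \partial_tu(0)=f_2,\qquad f_1,f_2\in C_c^\infty(X),
\]
and let $u_e(t)$ be the projection of $u(t)$ onto the span of the eigenfunctions of $-\Delta$.

\begin{thm}\label{t:wave}
Let $X$ satisfy \emph{(A1)} and \emph{(A2)}, and let $\chi\in C_c^\infty(X)$. Then $u_e(t)$ is a finite sum, and
\[
u(t)=u_e(t)+u_0+t^{-1/2}\sum_{l=1}^{l_0}\sum_\pm e^{\pm it\nu_l}b_{l,0,\pm}+u_r(t),
\]
where $u_0$ and the $b_{l,0,\pm}$ are independent of $t$, $l_0$ depends only on $X$, and for large $t$
\[
\|\chi u_r(t)\|_{L^2}\le Ct^{-1}\big(\|f_1\|_{H^{m_0}}+\|f_2\|_{H^{m_0}}\big).
\]
Here $m_0$ is an absolute constant, and $C$ depends on $X$, $\chi$ and the supports of the data.

If the lengths of the components of $Y$ have algebraic ratios, for instance if there is only one end, then for every $k_0\in\mathbb N$ we have
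\[
\Big\|\chi\Big(u(t)-u_e(t)-u_0-\sum_{k=0}^{k_0-1}t^{-1/2-k}\sum_{l=1}^\infty\sum_\pm e^{\pm it\nu_l}b_{l,k,\pm}\Big)\Big\|_{L^2}=O(t^{-k_0}),
\]
with $\sum_l\|\chi b_{l,k,\pm}\|_{L^2}<\infty$ for each $k$.
\end{thm}

The coefficients are those computed in \cite{CD2} in terms of generalized eigenfunctions. Theorem \ref{t:wave} follows from Theorem \ref{t:res} and the results of \cite{CD1,CD2}, and the rest of the paper is devoted to Theorem \ref{t:res}.

We outline the proof. Near an end, a geodesic has a conserved angular momentum $\eta$. Put $\mu=\eta^2-1$. The geodesic escapes if $\mu<0$. If $\mu>0$ it turns back after a time of roughly $\mu^{-1/2}$, during which nearby geodesics are sheared apart by roughly $\mu^{-3/2}$. Near $\mu=0$, the set of trapped directions therefore resembles the sequence $\{k^{-2}\}$ with each point replaced by a small copy of the whole set. It contains long nearly arithmetic progressions, so it is not porous. However, each progression lies close to a large gap, namely $\{\mu<0\}$. Lemma \ref{l:gaps} expresses this by an inequality with exponent $8/3$, and what matters is that this exceeds $2$.

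If \eqref{e:main} fails, there is a very accurate quasimode with almost no flux into the ends. We rescale it at a wave packet and pass to a limit $v\in\cS'(\R)$. Then $v$ vanishes on the gaps of the forward trapped set, and $\hat v$ vanishes on those of the backward trapped set. At a badly chosen packet the limit has no gaps. We therefore choose the packet to maximize the amplitude times a weight, designed so that any bad packet is beaten by one further along the flow. At the maximum, $\hat v$ has a gap and $v$ has gaps at infinitely many scales, which is impossible.

For manifolds with cylindrical ends, high energy resolvent bounds were first proved in \cite{CD1}. That paper treats warped product ends which widen toward infinity. It allows hyperbolic trapping, as long as this is separated from the ends by the widening region; see also \cite{CD4}. Star-shaped waveguides and convex obstacles in a strip are treated in \cite{CD3}. Our use of a one dimensional energy in Lemma \ref{l:ode} follows \cite[Section 2]{CD1}.

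For compact hyperbolic trapped sets, polynomial bounds under a pressure condition are due to Nonnenmacher and Zworski \cite{NZ}. Bourgain and Dyatlov \cite{BD} removed that condition for convex cocompact surfaces using the fractal uncertainty principle, and variable curvature is treated in \cite{DJN,Va,Ta}. From these papers we take the idea of playing forward against backward trapping by means of a uniqueness theorem in Fourier analysis. Their results need uniform hyperbolicity and porosity, and we do not use them. That porosity is needed only along a sparse sequence of scales was also observed in \cite[Remark 2.6]{BF}. A different kind of uncertainty principle, which exploits a nonlinear phase, is developed in \cite{CoD} and used for cusps in \cite{CLT}. The reduction to Poincar\'e sections is as in \cite{NSZ}, and choosing a blow-up point by maximizing a weighted quantity is a familiar device in geometric analysis.

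\subsection{Notation}
We collect the main notation for reference.
\begin{itemize}
\item $h=1/\lambda$ and $\mu=\eta^2-1$. The twist $T$ and $\kappa=1/|T'|$ are defined in Section \ref{s:twist}.
\item $\cC$ is a compact set of unit vectors and $\Sin,\Sout\subset\cC$ are cross sections at the ends.
\item $p$ is a wave packet, $a_\pm$ are its widths, $v_p$ is the solution rescaled at $p$, and $p_{s,z}$ is a nearby packet; see Section \ref{s:packets}.
\end{itemize}
Positive constants $c$ and $C$ may depend on $X$ and may vary from one occurrence to the next. We write $a\approx b$ if $cb\le a\le Cb$.

\section{Scattering by the ends}

We multiply $g$ by a constant so that \eqref{e:collar} holds for $r\ge-3$, put $r=-3$ on the rest of $X$, and write $X_R=\{r\le R\}$. We usually suppress the dependence on the choice of end.

Since $2(1+V)K=-(\log(1+V))''$, we have $V>0$, $V'<0$ and $V''>0$ for $r<0$. Moreover, for $-1\le r\le0$ and all $k\ge1$, $\epsilon>0$,
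\begin{equation}\label{e:V}
V\le|V'|,\qquad |V^{(k)}|\le C_{k,\epsilon}V^{1-\epsilon}.
\end{equation}
The first inequality follows from convexity. The second is the Landau--Kolmogorov interpolation inequality on the half line $[r,\infty)$, where $\sup V=V(r)$.

\subsection{The twist map}\label{s:twist}
Let $(\zeta,\eta)$ be dual to $(r,y)$. Along a unit speed geodesic $\eta$ is constant and $\zeta^2=V(r)-\mu$. Fix a small $\mu_0>0$. Let $\Sin$ and $\Sout$ be the sets of unit vectors over $r=-1$ with $\mu\le\mu_0$ and with $\zeta>0$ and $\zeta<0$ respectively. We extend them to $\mu\le3\mu_0$ when convenient.

A geodesic starting on $\Sin$ has $r\to\infty$ if $\mu<0$, and spirals toward $r=0$ if $\mu=0$. If $\mu>0$, it turns at the point $r_\mu$ where $V(r_\mu)=\mu$ and returns to $\Sout$ by the \emph{twist}
\[
(y,\eta)\mapsto(y+T(\eta),\eta),\qquad T=-2\partial_\eta S(\eta^2-1),\qquad S(\mu)=\int_{-1}^{r_\mu}\sqrt{V-\mu}\,dr .
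\]
Put $\kappa(\eta)=1/|T'(\eta)|$ if $\mu>0$, and $\kappa(\eta)=0$ if $\mu\le0$.

\begin{lemma}\label{l:twist}
If $\mu_0$ is small enough, then for $0<\mu\le3\mu_0$ we have $T'<0$ and
\[
\mu^{8/5}\le\kappa\le\mu^{7/5},\qquad|\kappa'|\le\mu^{1/4},\qquad|T^{(k)}|\le C_k\kappa^{-k}\quad(k\ge2).
\]
\end{lemma}
\begin{proof}
Write $1/|V'|=q(V)$. By convexity $q$ is decreasing, and by \eqref{e:V},
\[
cv^{-1+\epsilon}\le q(v)\le v^{-1},\qquad|q^{(k)}(v)|\le Cv^{-1-k-\epsilon}
\]
for every $\epsilon>0$. Up to a function which is smooth near $\mu=0$, we have $S(\mu)=\int_0^b\sqrt t\,q(\mu+t)\,dt$, with $b=V(-1)/2$. Hence $|S^{(k)}|\le C\mu^{1/2-k-\epsilon}$ for $k\ge1$. Integrating by parts and keeping only $t\le\mu^{1-2\epsilon}$ gives, for small $\mu$,
\begin{align*}
S''&=\frac12\int_0^bt^{-1/2}|q'(\mu+t)|\,dt+O(1)\\
&\ge\frac12\mu^{-1/2+\epsilon}\big(q(\mu)-q(\mu+\mu^{1-2\epsilon})\big)-C\ge c\mu^{-3/2+2\epsilon}.
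\end{align*}
Since $T'=-8\eta^2S''-4S'$, we get $-T'\ge c\mu^{-3/2+2\epsilon}$, as well as $|T^{(k)}|\le C\mu^{-1/2-k-\epsilon}$ for $k\ge1$. The assertions follow on taking $\epsilon$ small.
\end{proof}

\subsection{Reduction to Proposition \ref{p:apriori}}
Near each end, expand a function $u$ in the normalized modes $e^{i\eta_jy/h}$, with coefficients $u_j(r)$, and put $\mu_j=\eta_j^2-1$. Let $f\in L^2$ be supported in $X_{1/2}$. We call a solution $u\in H^2_{\mathrm{loc}}$ of
\begin{equation}\label{e:helm}
(-h^2\Delta-1)u=f
\end{equation}
\emph{outgoing} if, for $r\ge1/2$, each $u_j$ is a multiple of $e^{ir\sqrt{-\mu_j}/h}$. Here $\sqrt{-\mu}=i\sqrt\mu$ if $\mu>0$.

\begin{prop}\label{p:apriori}
There is an absolute constant $N_1$ such that, if $h>0$ is sufficiently small depending on $X$, every outgoing solution of \eqref{e:helm} obeys $\|u\|_{L^2(X_1)}\le h^{-N_1}\|f\|_{L^2}$.
\end{prop}

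\begin{proof}[Proof of Theorems \ref{t:res} and \ref{t:wave}]
Let $\lambda=1/h$. If $R$ had a pole at $\lambda$, its most singular Laurent coefficient would give a nontrivial outgoing solution with $f=0$. The proposition excludes this for large $\lambda$. The remaining real poles are finite in number and of finite rank, by meromorphy.

Let $F\in L^2$ be supported in $X_R$. Let $R_0(\lambda)$ be the Dirichlet resolvent on the ends. On each mode its kernel is $\tau^{-1}\sin(\tau\min(r,r'))e^{i\tau\max(r,r')}$ with $\Im\tau\ge0$. This kernel and its $r$ derivative are bounded on bounded sets, uniformly in $\tau$. Let $\chi_1(r)$ be $1$ near $X_0$ and supported in $X_{1/2}$. Then
\[
u=R(\lambda)F-(1-\chi_1)R_0(\lambda)(F|_{r>0})
\]
is an outgoing solution of \eqref{e:helm} with $\|f\|\le Ch^2\|F\|$. Since each $|u_j|$ is nonincreasing for $r\ge1/2$, we have $\|u\|_{L^2(X_R)}\le C\|u\|_{L^2(X_1)}$. This gives \eqref{e:main} for $\lambda>0$, and the case $\lambda<0$ follows by taking adjoints.

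By \cite[Theorem 5.6]{CD1}, the bound \eqref{e:main} extends to a resonance-free neighborhood of the high energy real axis, whose width is a negative power of $|\lambda|$ determined by $N_0$. This is the resolvent hypothesis of \cite[Theorems 3.2 and 4.1]{CD2}; see Remark 3.4 there. The first of those theorems also requires a power lower bound on $\nu_l$, and here $\nu_l\ge cl$. The second requires $\nu_{l+1}-\nu_l\ge c\nu_l^{-N}$ for some $N$, which holds for algebraic ratios by Liouville's theorem. Their conclusions are the two expansions in Theorem \ref{t:wave}.
\end{proof}

\subsection{Separation of variables}
The modes of a solution of \eqref{e:helm} obey, with $G=(1+V)f_j$ and $\mu=\mu_j\ge-1$,
\begin{equation}\label{e:ode}
-h^2w''-(V-\mu)w=G,\qquad hw'(1)=i\sqrt{-\mu}\,w(1).
\end{equation}

\begin{lemma}\label{l:ode}
Let $w$ solve \eqref{e:ode} on $[r_*,1]$, where $-2\le r_*\le-1$. Then
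\begin{equation}\label{e:ode1}
\sup|w|\le Ch^{-2}\big(|w(r_*)|+|hw'(r_*)|+\|G\|\big).
\end{equation}
If $\mu\le-h$, then also
\begin{equation}\label{e:ode2}
|w(-1)|+|hw'(-1)|\le C\big(|w(1)|+h^{-3/2}\|G\|\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $E=|hw'|^2+(V-\mu)|w|^2$. Then $E'=V'|w|^2-2\Re(G\bar w')$, so $E\le E(r_*)+2\|G\|\|w'\|$. Pairing \eqref{e:ode} with $w$ and using $\Re(w'\bar w)(1)\le0$ gives
\[
\int|hw'|^2-(V-\mu)|w|^2\le\|G\|\|w\|+h^2|w'w|(r_*).
\]
Adding the bound for $\int E$ yields
\[
\|hw'\|^2\le C\big(|w(r_*)|^2+|hw'(r_*)|^2+\|G\|\|w'\|+\|G\|\|w\|\big),
\]
and \eqref{e:ode1} follows because $\sup|w|\le|w(r_*)|+2\|w'\|$.

Where $V>\mu$, the function $\tilde E=E/(V-\mu)$ obeys
\begin{equation}\label{e:mono}
(\tilde E^{1/2})'\ge-h^{-1}(V-\mu)^{-1/2}|G|,
\end{equation}
because $V'\le0$. Integrating over $[-1,1]$ gives \eqref{e:ode2}.
\end{proof}

For $\mu\le3\mu_0$, let $w_+$ be the WKB solution of the homogeneous equation near $r=-1$ with $w_+(-1)=1$ and $hw_+'(-1)=i\sqrt{V(-1)-\mu}+O(h)$. We prove the next lemma in Appendix \ref{s:app}.

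\begin{lemma}\label{l:reflect}
Let $h^{3/4}\le\mu_*\le2\mu_0$ and $|\mu-\mu_*|\le\mu_*^{6/5}$. Then \eqref{e:ode} with $G=0$ has a solution whose Cauchy data at $r=-1$ agree up to $O(h^\infty)$ with those of $w_++e^{i\Theta}\overline{w_+}$. Here $\Theta=2S(\mu)/h+\vartheta(\mu)$, and $\vartheta$ is real with $|\vartheta^{(k)}|\le C_k\mu_*^{-6k/5}$ for $k\ge1$.
\end{lemma}

We prove Proposition \ref{p:apriori} by contradiction. For the rest of the paper, $h$ tends to zero along a sequence and $u=u(h)$ is an outgoing solution of \eqref{e:helm} with
\[
\|u\|_{L^2(X_1)}=1,\qquad\|f\|\le h^{N_1}.
\]
We pass to subsequences freely. We call a quantity \emph{negligible} if it is $O(h^\infty)+O(h^{-C_0}\|f\|^{1/2})$ for an absolute constant $C_0$. The number $N_1$ is chosen at the end of Section \ref{s:proof}.

Write the Cauchy data of $u_j$ at $r=-1$ as those of $\alpha_j^{\mathrm{in}}w_++\alpha_j^{\mathrm{out}}\overline{w_+}$. Green's formula on $X_1$ gives $\sum_{\mu_j<0}h\sqrt{-\mu_j}\,|u_j(1)|^2\le\|f\|$. By \eqref{e:ode2}, therefore,
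\begin{equation}\label{e:open}
\alpha_j^{\mathrm{in}}\text{ and }\alpha_j^{\mathrm{out}}\text{ are negligible if }\mu_j\le-h .
\end{equation}
The solution in Lemma \ref{l:reflect} is $O(h^{-2})$ by \eqref{e:ode1}, and its Wronskian with $u_j$ vanishes at $r=1$. Hence that Wronskian is negligible at $r=-1$, which means that
\begin{equation}\label{e:closed}
\alpha_j^{\mathrm{out}}-e^{i\Theta(\mu_j)}\alpha_j^{\mathrm{in}}\text{ is negligible if }h^{3/4}\le\mu_j\le2\mu_0 .
\end{equation}
These two statements also hold for $\bar u$. Thus each result below has a \emph{mirror image}, obtained by reversing the direction of the flow.

\section{The geodesic flow}

Let $\cC$ be the set of unit vectors based in $X_{-1}$. We use two kinds of cross sections to the flow. The first are $\Sin$ and $\Sout$. The second are the \emph{normal sections}: the normal section at $\rho\in\cC$ consists of the unit vectors near $\rho$ which are based on the geodesic orthogonal to $\rho$. Each section has symplectic coordinates $(y,\eta)$, giving position along the base curve and tangential momentum.

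A \emph{move} is a passage from one section to another along the flow. It is either a twist, or a Poincar\'e map with flight time bounded by a fixed constant, in which case we call it \emph{regular}. An orbit which leaves $\cC$ other than through $\Sin$ returns to $\cC$ in bounded time.

A tangent vector to a section is the same as a normal Jacobi field $J$. We call it \emph{vertical} if $dy=0$, that is if $J=0$ at the base point, and \emph{divergent} if $JJ'\ge0$ there. Since $K\le0$, the forward flow preserves divergence, and it does not decrease $J^2+J'^2$ for a divergent vector.

In the universal cover $\tilde X$, the directions at any point are in homeomorphic correspondence with the circle at infinity. Busemann functions are $C^2$ \cite{HI}, so the vectors in a section with a given forward endpoint form a $C^1$ \emph{stable curve}. It is tangent to the continuous line field $E^s$ given by the Jacobi fields which are bounded in forward time. Let $E^u$ be the mirror image of $E^s$. Near $\cC$ we have $K<0$, so $JJ'<0$ on $E^s$ and $JJ'>0$ on $E^u$. In particular $E^s$ is uniformly transversal to all divergent vectors.

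The vector $\partial_y$ corresponds to $J=\pm\zeta$, so it has $JJ'<0$ on $\Sin$ and $JJ'>0$ on $\Sout$. It follows that divergent vectors on $\Sin$ have $|d\eta|\ge c|dy|$, and the twist stretches them by a factor $\approx1/\kappa$. It also follows that $|dy|\le C|d\eta|$ along $E^s$ on $\Sout$. Pulling this back by the twist shows that the slope $m=d\eta/dy$ of $E^s$ obeys
\begin{equation}\label{e:slope}
m=\kappa+O(\kappa^2)\quad\text{on }\Sin .
\end{equation}
This includes the case $\mu\le0$, where $E^s$ is spanned by $\partial_y$.

We say that a unit vector \emph{escapes} if $r\to\infty$ along its forward geodesic. This is an open condition which depends only on the forward endpoint. Let $\Gamma$ be the set of vectors which do not escape.

\begin{lemma}\label{l:Gamma}
\emph{(a)} The set $\Gamma$ contains no $C^1$ arc of a section which is transversal to $E^s$.

\emph{(b)} There is $C>0$ such that, if $(y_0,\eta_0)\in\Sin$ and $\eta_0^2-1$ is positive and small enough, then the vertical segments from $(y_0,\eta_0)$ to $(y_0,\eta_0\pm C\kappa(\eta_0))$ both meet $\Gamma$.
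\end{lemma}
\begin{proof}
(a) The endpoints of such an arc fill an arc at infinity. The rays from a point over the interior of $X_0$ to these endpoints sweep out a sector in $\tilde X$. Since $K\le0$, this sector contains arbitrarily large balls, and hence a point with $r>0$. The ray through that point escapes.

(b) The circles $\{\eta=\pm1\}\subset\Sout$ have divergent tangent vectors. Suppose all the vectors on one of them escaped. The value of $\eta$ at their last crossing of $\Sin$ would be a smooth function on the circle. It would have no critical point, because $d\eta\ne0$ on nonzero divergent vectors on $\Sin$. This is impossible, so each circle meets $\Gamma$, and is crossed transversally by a stable curve contained in $\Gamma$. If $C$ is large, Lemma \ref{l:twist} shows that the twist carries each of our segments to a curve which is close to one of these circles and winds twice around it. Such a curve meets the stable curve.
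\end{proof}

The next lemma is our substitute for porosity.

\begin{lemma}\label{l:gaps}
There is $c>0$ such that for all $\rho\in\cC$ and $0<a\le1$, there is an arc of escaping directions at the base point of $\rho$ whose length is at least
\[
c\,a\,(1+d/a)^{8/3},
\]
where $d$ is its angular distance from $\rho$.
\end{lemma}
\begin{proof}
Put $\rho_0=\rho$. If $\rho_k\in\Sin$, stop if $\mu\le0$, and otherwise let $\rho_{k+1}$ be its image under the twist. If $\rho_k\notin\Sin$, let $\rho_{k+1}$ be the first point of its forward orbit which either is in $\Sin$, or is in $\cC$ at a time at least $1$. Let $\Phi_k$ be the corresponding move, and let $\Lambda_k$ be the factor by which a vertical vector at $\rho_0$ has been stretched on reaching $\rho_k$. Of any two consecutive moves, one spends a fixed time in a compact set where $K<0$. Hence
\begin{equation}\label{e:growth}
\Lambda_k\ge ce^{c(k-l)}\Lambda_l,\qquad k\ge l.
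\end{equation}
Put $L_k=\Lambda_{k+1}/\Lambda_k$. By Lemma \ref{l:twist}, within distance $c/L_k$ of $\rho_k$ the map $\Phi_k$ stretches divergent vectors by a factor $\approx L_k$, and obeys $|D\Phi_k|\le CL_k$ and $|D^2\Phi_k|\le CL_k^2$.

We claim that, for a small fixed $\epsilon$, the vertical arc of radius $\epsilon/\Lambda_k$ about $\rho_0$ is carried to an arc $\gamma_k$ through $\rho_k$ of bounded curvature, and that the stretching factor along it is within a factor $2$ of $\Lambda_k$. This is the usual distortion argument. Suppose that, on some subarc about $\rho_0$, the stretching factor at each step $l\le k$ is within a factor $3$ of $\Lambda_l$. The image at step $l$ then has length $O(\epsilon\Lambda_l/\Lambda_k)$, so for $l<k$ it lies in the region just described. Since $\Phi_l$ preserves area, at a point where it stretches the arc by $L$ it changes the curvature $\mathfrak k$ to at most $L^{-3}\mathfrak k+C$. By \eqref{e:growth}, all the curvatures are bounded. The derivative of $\log L$ along the arc is therefore $O(L_l)$, so $\log L$ varies by at most $C$ times the length of the image. Summing over $l$ with \eqref{e:growth}, we find that the logarithm of the total stretching factor varies by $O(\epsilon)$. The claim follows by continuity.

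Now let $k$ be the last index with $\omega:=a\Lambda_k\le1$, and let $\omega_*>0$ be a small constant.

Suppose first that $\omega\ge\omega_*$. The arcs $\gamma_k$ are divergent, have length $\approx\epsilon$, and have bounded curvature. By Lemma \ref{l:Gamma}(a) and the Arzel\`a--Ascoli theorem, $\gamma_k$ contains an escaping subarc of length at least $c$. Pulling it back gives an arc with length at least $ca$ and with $d\le Ca$.

Suppose next that $\omega<\omega_*$. Then no regular move follows $\rho_k$, so $\rho_k\in\Sin$ and $\kappa\le C\omega$ there. By Lemma \ref{l:twist}, $\mu\le C\omega^{5/8}$. Since $|d\eta|\ge c|dy|$ along $\gamma_k$, this arc contains a subarc of length at least $c$ on which $\mu<0$, at distance $O(\omega^{5/8})$ from $\rho_k$. Pulling it back gives an arc with length at least $ca/\omega$ and with $d\le Ca\omega^{-3/8}$.
\end{proof}

\section{Wave packets}\label{s:packets}

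\subsection{Packets and profiles}
To each section $\Sigma$ we attach a function $u_\Sigma$ of $y\in\R$. For $\Sin$ it is the periodic function with Fourier coefficients $(V(-1)-\mu_j)^{1/4}\alpha_j^{\mathrm{in}}$, cut off smoothly between $\mu=2\mu_0$ and $\mu=3\mu_0$. For $\Sout$ it is defined in the same way. For the normal section at $\rho$, we microlocalize $u$ to a fixed small neighborhood of $\rho$ and restrict it to the base curve. In each case we normalize so that $|u_\Sigma|^2dy$ is the flux to leading order.

We use two standard facts about operators of real principal type \cite[Chapters 10 and 12]{Zw}, \cite{NSZ}, both valid up to negligible errors. First, $u$ is determined microlocally near a point of $\Sigma$ by $u_\Sigma$. Second, if $\Phi:\Sigma\to\Sigma'$ is a regular move, then microlocally $u_{\Sigma'}=\mathcal Fu_\Sigma$, where $\mathcal F$ is a semiclassical Fourier integral operator which quantizes $\Phi$ and is unitary to leading order. By \eqref{e:open} and propagation of singularities,
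\begin{equation}\label{e:escape}
u\text{ is microlocally negligible near each escaping point of }\cC .
\end{equation}

A \emph{packet} $p$ consists of a point $\rho$ of a section $\Sigma$, together with vectors $e_+\in E^u(\rho)$ and $e_-\in E^s(\rho)$ such that $(dy\wedge d\eta)(e_+,e_-)=h$. For $z=(x,\xi)\in\R^2$ put
\[
\rho_z=\rho+xe_++\xi e_-
\]
in the coordinates $(y,\eta)$. Let $\cU_p$ be the unitary operator, a Weyl translation times a metaplectic operator, which quantizes this affine map from $(x,D_x)$ to $(y,hD_y)$. The \emph{profile} of $u$ at $p$ is
\[
v_p=\cU_p^*u_\Sigma\in\cS'(\R).
\]
The mirror image exchanges $x$ with $\xi$, and so exchanges a profile with its Fourier transform.

Modulo $E^s$, the vector $e_+$ is congruent to a vertical vector. Let $a_+$ be the length of that vector, measured as an angle. Given a point at infinity, let $t_+$ be the angle from $\rho$ to the direction pointing toward it, divided by $a_+$. We choose the sign so that the vertical vector just mentioned points toward increasing $t_+$. Let $a_-$ and $t_-$ be the mirror images of $a_+$ and $t_+$. Then $a_\pm\approx|e_\pm|$ and $a_+a_-\approx h$.

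We only use packets on whose scale the flow is nearly linear. For $\delta\in\{1/100,1/400\}$, let $\cP_\delta$ be the set of packets with $a_\pm\ge h^{1-\delta}$ which are of one of the following types:
\begin{enumerate}
\item[(i)] $\rho\in\cC$, $\Sigma$ is the normal section at $\rho$, and $a_+=a_-$;
\item[(ii)] $\Sigma=\Sin$ and $\kappa\le a_+/a_-\le1$;
\item[(iii)] $\Sigma=\Sout$ and $\kappa\le a_-/a_+\le1$.
\end{enumerate}
All these have $a_\pm\le Ch^\delta$. Put $\gamma=1/1000$. We always take $|z|\le h^{-\gamma}$, so that $|z|a_\pm\to0$.

For every $\epsilon>0$, if $\rho'=(y',\eta')$ is close enough to $\rho=(y,\eta)$, then
\begin{equation}\label{e:reg}
|m(\rho')-m(\rho)|\le\epsilon\min(1,a_+/a_-)+C|\eta'-\eta|,
\end{equation}
uniformly in $p\in\cP_\delta$. Indeed, if $a_+/a_-$ is bounded below, this is the continuity of $E^s$. If $a_+/a_-$ is small, then $p$ is of type (ii), and \eqref{e:reg} follows from \eqref{e:slope} because $\kappa$ is Lipschitz and $\kappa(\eta)\le a_+/a_-$. We also have $|m(\rho)|\le C\min(1,a_+/a_-)$, so the $\eta$ coordinates of $\rho_z$ and $\rho$ differ by $O(|z|a_+)$. By \eqref{e:reg} and its mirror image, it follows that
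\begin{equation}\label{e:frames}
E^u(\rho_z)\text{ and }E^s(\rho_z)\text{ are }o(1)\text{ close to the }x\text{ and }\xi\text{ axes in the coordinates }z.
\end{equation}

\subsection{Sliding a packet}
Fix $s\in\R$, and suppose that $p\in\cP_\delta$ satisfies
\begin{equation}\label{e:room}
e^sa_+\ge h^{1-\delta},\qquad e^{-s}a_-\ge h^{1-\delta}.
\end{equation}
We define a new packet $p_{s,z}\in\cP_\delta$. Start with the packet at $\rho_z$ whose vectors are $e^se_+$ and $e^{-s}e_-$, adjusted by $o(1)$ as in \eqref{e:frames} so as to lie in $E^u$ and $E^s$. Carry it along the flow, forward if $s<0$ and backward if $s>0$, until it is within a bounded factor of one of the three types. Finally, bring it into $\cP_\delta$ by a bounded rescaling and, if necessary, one regular move. The bounds in this last step are independent of $s$.

Let us check that this is possible, say for $s<0$. A regular move changes $a_+/a_-$ by a bounded factor, and the twist multiplies it by a factor $\approx\kappa^{-2}$. We keep moving while $a_+/a_-<1$. On reaching $\Sin$ we stop at type (ii) if $a_+/a_-\ge\kappa$. Otherwise we apply the twist, after which $a_+/a_-\le C/\kappa$, and we stop at type (iii) if the ratio is at least $1$. The process ends after $O(1+|s|)$ moves, as in \eqref{e:growth}. Up to factors depending only on $s$,
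\begin{equation}\label{e:during}
\begin{gathered}
\text{regular moves are made with }a_\pm\approx\sqrt h,\\
\text{twists are made with }a_+\approx\sqrt{h\kappa}\ge h^{1-\delta}\text{ on }\Sin .
\end{gathered}
\end{equation}
The lower bounds on $a_\pm$ are preserved by \eqref{e:room}. Writing primes for the quantities attached to $p'=p_{s,z}$, we have
\begin{equation}\label{e:widths}
a_+'\ge ce^sa_+,\quad a_-'\le Ce^{-s}a_-\quad(s\le0),\qquad\qquad a_+'\le Ce^sa_+,\quad a_-'\ge ce^{-s}a_-\quad(s\ge0).
\end{equation}
In what follows $s$ is fixed as $h\to0$, and \emph{constants $c$ and $C$ do not depend on $s$}.

\begin{lemma}\label{l:angles}
Fix $s$ and $\epsilon>0$. There is $\theta_0>0$ such that the following holds for small $h$. If $p'=p_{s,z}$, then there are $\beta_\pm\approx e^{\pm s}$ such that the coordinates of a point at infinity obey
\[
|t_+-x-\beta_+t_+'|\le\epsilon(|z|+|t_+'|),\qquad|t_--\xi-\beta_-t_-'|\le\epsilon(|z|+|t_-'|).
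\]
The first estimate holds provided that $|t_+|a_+\le\theta_0$ if $s\ge0$, or $|t_+'|a_+'\le\theta_0$ if $s\le0$. The second holds provided that $|t_-'|a_-'\le\theta_0$ if $s\ge0$, or $|t_-|a_-\le\theta_0$ if $s\le0$.
\end{lemma}
\begin{proof}
The two estimates are mirror images, so we prove the first. We follow the construction of $p'$. To compare directions at $\rho$ and at $\rho_z$, we go along a stable curve from the vertical line through $\rho$ to the vertical line through $\rho_z$. On the way, $y$ changes by $O(|z|\max a_\pm)$, and $\eta$ stays within $O((|t_+|+|z|)a_+)$ of its value at $\rho$. Along this curve $|dx|\le C|m-m(\rho)|\,|dy|/a_+$. By \eqref{e:reg}, with a small $\epsilon'$ in place of $\epsilon$, the total change in $x$ is at most
\[
C\epsilon'|z|+C|z|(\max a_\pm)(|t_+|+|z|)=C\epsilon'|z|+o(|t_+|+|z|).
\]
This proves the estimate for the packet with which the slide begins, with $\beta_+=e^s$.

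A move carries a short vertical arc at the earlier point to an arc with nearly constant tangent vector at the later point. For the twist this holds on $|\eta'-\eta|\le C\theta_0\kappa$, by Lemma \ref{l:twist}. Since $E^s$ is continuous, the stable curves project the image arc nearly linearly onto the vertical line at the later point. The move takes $e_+$ to $e_+$, so it changes $t_+$ by a factor which is as close to $1$ as we wish when the angle at the later point is small. There are boundedly many moves, and the final rescaling multiplies $t_+$ by a bounded factor.
\end{proof}

We next compare profiles. Let $\phi(x)=\pi^{-1/4}e^{-x^2/2}$. Let $\cT_z$ be translation by $z$ in phase space, and let $\cD_s\psi(x)=e^{-s/2}\psi(e^{-s}x)$. Define
\[
\|v\|_n=\sup_{z\in\R^2}\la z\ra^{-n}|\la v,\cT_z\phi\ra| .
\]
Expanding in the states $\cT_z\phi$ shows that $|\la v,\cT_z\psi\ra|\le C\la z\ra^n\|v\|_n$ for $\psi$ in a bounded subset of $\cS$, and that
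\begin{equation}\label{e:dilate}
\|\cD_s^{-1}\cT_z^{-1}v\|_n\le Ce^{(n+1)|s|}\la z\ra^n\|v\|_n .
\end{equation}
The functions $u_\Sigma$ are polynomially bounded in $L^\infty$. Hence there is an absolute constant $C_1$ such that
\begin{equation}\label{e:trivial}
|\la v_p,\cT_z\phi\ra|\le Ch^{-C_1}\quad\text{for all }z\in\R^2 .
\end{equation}
Put $\varepsilon_n=h^{\gamma n/2}$. We use only two values of $n$, both absolute constants greater than $2C_1/\gamma$. We take $N_1$ so large that negligible quantities are $o(\varepsilon_n)$ for both.

\begin{lemma}\label{l:profiles}
Fix $n$ and $s$. For small $h$, each of the two numbers $\|v_{p_{s,z}}\|_n$ and $\|\cD_s^{-1}\cT_z^{-1}v_p\|_n$ is at most $C$ times the other, plus $o(\varepsilon_n)$.
\end{lemma}
\begin{proof}
The distribution $\cD_s^{-1}\cT_z^{-1}v_p$ is the profile formed with center $\rho_z$ and basis $(e^se_+,e^{-s}e_-)$. By \eqref{e:frames}, this basis differs from the one with which the slide begins by a matrix $I+o(1)$.

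Consider a move from $\Sigma$ to $\Sigma'$, and let $\cU$ and $\cU'$ be the operators of the packet before and after it. We claim that, for $|z_1|\le Ch^{-\gamma}$ and $\psi_1$ in a bounded subset of $\cS$,
\begin{equation}\label{e:move}
\la u_\Sigma,\cU\cT_{z_1}\psi_1\ra=\la u_{\Sigma'},\cU'\cT_{z_2}\psi_2\ra+\text{negligible},
\end{equation}
where $z_2=z_1+o(|z_1|)$ and $\psi_2=b\psi_1+o(1)$ in $\cS$, with $|b|=1$. We claim the same for the inverse move.

For a regular move we have $a_\pm\approx\sqrt h$, by \eqref{e:during}. The claim is then the standard fact that a Fourier integral operator maps a coherent state with Schwartz profile to a coherent state at the image point, the profile being transformed to leading order by the metaplectic operator of the differential \cite{GUW}.

For a twist, \eqref{e:during} gives $a_+/\kappa=O(h^\delta)$ and $\kappa\ge ch$. Hence $\mu\ge ch^{5/7}$, which is much larger than $h^{3/4}$. Up to $O(h^\infty)$, the frequencies of $\cU\cT_{z_1}\psi_1$ lie within $\kappa$ of the central frequency $\eta$. By \eqref{e:closed}, the twist acts on them by the multiplier $e^{i\Theta}$. In the variable $\eta/a_+$, Lemmas \ref{l:twist} and \ref{l:reflect} show that the derivatives of $2S/h$ of order $k\ge3$ are
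\[
O(h^{-1}a_+^k\kappa^{1-k})=O(h^\delta),
\]
and that those of $\vartheta$ of order $k\ge1$ are $O((a_+/\kappa)^k)=O(h^\delta)$. We may thus replace $\Theta$ by a constant plus the quadratic Taylor polynomial of $2S/h$ at $\rho_{z_1}$, at the cost of an $o(1)$ change of the profile in $\cS$. The resulting multiplier quantizes the linearization of the twist at $\rho_{z_1}$. Since $|z_1|a_+=o(\kappa)$, the function $T'$ changes by a factor $1+o(1)$ between $\rho$ and $\rho_{z_1}$. This proves \eqref{e:move}.

Apply \eqref{e:move} to each move in the slide, and then make the final bounded rescaling. We find that, for $|z_1|\le h^{-\gamma}$, pairing either profile with $\cT_{z_1}\phi$ is the same, up to negligible errors, as pairing the other with some $\cT_{z_2}\psi$. Here $\la z_2\ra\approx\la z_1\ra$, and each seminorm of $\psi$ is bounded independently of $s$ for small $h$. This bounds the contribution of $|z_1|\le h^{-\gamma}$ to each norm. By \eqref{e:trivial}, the remaining $z_1$ contribute $O(h^{\gamma n-C_1})=o(\varepsilon_n)$.
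\end{proof}

\subsection{A maximum principle}
We apply the following lemma twice, with different weights.

\begin{lemma}\label{l:max}
Let $k\ge C_1$ and $n=5k/\gamma$. Let $W:\cP_\delta\to(0,Ch^{-k}]$ satisfy
\[
W(p_{0,z})\ge c\la z\ra^{-k}W(p),\qquad\sup_{p\in\cP_\delta}\|v_p\|_nW(p)\ge ch^k .
\]
For each $h$, choose $p$ at which $\|v_p\|_nW(p)$ is at least half its supremum. Then $\|v_p\|_n\ge ch^{2k}$, and along a subsequence $v_p/\|v_p\|_n$ converges in $\cS'$ to some $v\ne0$. For each fixed $s$ and $z$ such that \eqref{e:room} holds,
\begin{equation}\label{e:max}
|\la v,\cT_z\cD_s\phi\ra|\le C\limsup_{h\to0}\frac{W(p)}{W(p_{s,z})}.
\end{equation}
\end{lemma}
\begin{proof}
The lower bound on $\|v_p\|_n$ is immediate, and it gives $\varepsilon_n=o(\|v_p\|_n)$. By Lemma \ref{l:profiles} and the choice of $p$,
\[
|\la v_p,\cT_z\cD_s\phi\ra|\le C\|v_{p_{s,z}}\|_n+o(\varepsilon_n)\le\Big(C\frac{W(p)}{W(p_{s,z})}+o(1)\Big)\|v_p\|_n .
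\]
This gives \eqref{e:max} for any limit $v$. Taking $s=0$ gives $|\la v_p,\cT_z\phi\ra|\le C\la z\ra^k\|v_p\|_n$ for $|z|\le h^{-\gamma}$, and larger $z$ are handled by \eqref{e:trivial}. Since $n>k$, the supremum defining $\|v_p\|_n$ is attained in a fixed bounded set. The normalized profiles are bounded in $\cS'$, so a subsequence converges. Its pairings with $\cT_z\phi$ converge locally uniformly in $z$, so the limit is not zero.
\end{proof}

As $s\to\infty$, the functions $e^{s/2}\cD_{-s}\phi$ converge to a nonzero multiple of $\delta_0$. Hence, for an open interval $I$ and bounds which hold locally uniformly on $I$,
\begin{equation}\label{e:vanish}
\begin{aligned}
\la v,\cT_{(x,0)}\cD_{-s}\phi\ra=O(e^{-s})\ \text{ for }x\in I\quad&\Longrightarrow\quad v=0\text{ on }I,\\
\la v,\cT_{(0,\xi)}\cD_s\phi\ra=O(e^{-s})\ \text{ for }\xi\in I\quad&\Longrightarrow\quad\hat v=0\text{ on }I .
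\end{aligned}
\end{equation}

\section{Proof of Proposition \ref{p:apriori}}\label{s:proof}

Put $\theta_h=1/\log(1/h)$. Let $\cE_+(p)$ be the set of values of $t_+$, with $|t_+|a_+<\theta_h$, for which the corresponding direction escapes. Let $\cE_-(p)$ be its mirror image. We first show that limiting profiles vanish on these sets. We then find a packet for which the sets are too large for a nonzero limit to exist.

\subsection{Vanishing on escaping directions}

\begin{prop}\label{p:vanish}
Let $p\in\cP_{1/100}$ satisfy $\|v_p\|_n\ge\varepsilon_n$, and suppose that $v_p/\|v_p\|_n\to v$ in $\cS'$. If a fixed open interval $I$ is contained in $\cE_+(p)$ along a subsequence, then $v=0$ on $I$. If $I$ is contained in $\cE_-(p)$ along a subsequence, then $\hat v=0$ on $I$.
\end{prop}

In this subsection we work in the larger set $\cP_\delta$ with $\delta=1/400$. For a packet centered at $\rho$, let $d_1\le d_2$ be the angles from $\rho$ to the nearest directions in $\Gamma$ on its two sides. Both are zero if $\rho\in\Gamma$. Put
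\[
D(p)=\max\Big\{1,\ \frac{d_1}{a_+}\min\Big(1,\frac{d_2}{h^{1-3\delta}}\Big)\Big\}.
\]
Thus $D$ measures how deep the packet lies in an arc of escaping directions, with very short arcs discounted.

\begin{lemma}\label{l:deep}
Put $M=n+2$ and $n'=10M/\gamma$. For small $h$ and all $p\in\cP_\delta$,
\[
\|v_p\|_{n'}\le CD(p)^{-M}(\|v_p\|_n+\varepsilon_n).
\]
\end{lemma}
\begin{proof}
Put $W(p)=D(p)^M/(\|v_p\|_n+\varepsilon_n)$. By Lemma \ref{l:profiles} and \eqref{e:dilate},
\begin{equation}\label{e:local}
\|v_{p_{s,z}}\|_n+\varepsilon_n\le Ce^{(n+1)|s|}\la z\ra^n(\|v_p\|_n+\varepsilon_n).
\end{equation}
We also have $D(p_{0,z})\ge cD(p)/\la z\ra$. This is trivial if $D(p)\le C\la z\ra$. Otherwise, Lemma \ref{l:angles} shows that $d_1$ and $d_2$ decrease by at most a bounded factor.

Suppose that $\sup\|v_p\|_{n'}W(p)\to\infty$. Then Lemma \ref{l:max} applies with $k=2M$ and with $n'$ in place of $n$. It gives packets $p$ and a limit $v\ne0$ of $v_p/\|v_p\|_{n'}$. Since $\|v_p\|_{n'}\le\|v_p\|_n$, we have $D(p)\to\infty$. After passing to a subsequence, one of three cases holds.

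\emph{Case 1: $a_+=O(h^{1-\delta})$.} Then $p$ is of type (ii), with $\kappa=O(h^{1-2\delta})$. If $\mu>0$, Lemma \ref{l:Gamma}(b) gives $d_1,d_2=O(\kappa)$, and so
\[
D(p)\le1+C\kappa^2/(a_+h^{1-3\delta})=O(1).
\]
Hence $\mu<0$. Since the directions with $\mu=0$ lie in $\Gamma$, we have $|\mu|/a_+\to\infty$. Here $E^s$ is spanned by $\partial_y$, so the change in $\eta$ from $\rho$ to $\rho_z$ is a multiple of $x$, of size $O(a_+|x|)$. If $\psi\in C_c^\infty(\R)$, the frequencies of $\cU_p\psi$ therefore lie in $\{\mu\le-h\}$ for small $h$. By \eqref{e:open}, $\la v_p,\psi\ra$ is negligible. Thus $v=0$, a contradiction.

In the remaining cases $a_+/h^{1-\delta}\to\infty$, so that $p_{-s,z}$ is defined for each fixed $s\ge0$.

\emph{Case 2: $d_1(p_{-s,z})$ is bounded below for some fixed $s\ge0$ and $z$.} Then the centers of the packets $p_{-s,z}$ converge, along a subsequence, to an escaping vector. By \eqref{e:escape} and \eqref{e:trivial}, $\|v_{p_{-s,z}}\|_{n'}=o(\varepsilon_{n'})$. By Lemma \ref{l:profiles} the same holds for $v_p$, contradicting the lower bound in Lemma \ref{l:max}.

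\emph{Case 3: $d_1(p_{-s,z})\to0$ for all fixed $s\ge0$ and $z$.} Let $p'=p_{-s,z}$. Since $d_1/a_+\to\infty$, Lemma \ref{l:angles} gives $d_1'/a_+'\ge ce^sd_1/a_+$. Together with \eqref{e:widths}, it also gives $d_2'\ge cd_2$ unless $d_2'\ge h^{1-3\delta}$. Hence $D(p')\ge ce^sD(p)$, and by \eqref{e:local},
\[
W(p)/W(p')\le C\la z\ra^ne^{(n+1-M)s}=C\la z\ra^ne^{-s}.
\]
By \eqref{e:max} and \eqref{e:vanish} we get $v=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:vanish}]
The two statements are mirror images. For the first, let $x$ lie in a compact subset of $I$, fix $s\ge0$, and form $p'=p_{-s,(x,0)}$ in $\cP_{1/400}$. By Lemma \ref{l:angles}, $d_1'\ge ce^sa_+'$. By \eqref{e:widths}, this is at least $ca_+\ge ch^{1-4\delta}$, which exceeds $h^{1-3\delta}$. Hence $D(p')\ge ce^s$. Lemmas \ref{l:profiles} and \ref{l:deep} and the bound \eqref{e:local} give
\[
|\la v_p,\cT_{(x,0)}\cD_{-s}\phi\ra|\le C\|v_{p'}\|_{n'}+o(\varepsilon_n)\le(Ce^{-s}+o(1))\|v_p\|_n .
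\]
Now apply \eqref{e:vanish}.
\end{proof}

\subsection{The weight}
From now on we work in $\cP_{1/100}$. A \emph{$\pm$ gap} of $p$ is a pair $(b,B)$ with $1\le b\le B\le\theta_h/a_\pm$ such that one of the open intervals $(b,B)$ and $(-B,-b)$ is contained in $\cE_\pm(p)$. The pair $(1,1)$ always qualifies. Put
\[
A_\pm(p)=\sup\big\{B\,b^{-5/2}:(b,B)\text{ is a }\pm\text{ gap of }p\big\}\in[1,1/a_\pm].
\]

\begin{lemma}\label{l:A}
Fix $s\ge0$, let $p'=p_{s,z}$, and put
\[
Q(b,B)=e^{-s}B\,\big(\la z\ra+e^{-s}b\big)^{-5/2}.
\]
If $(b,B)$ is a $+$ gap of $p$, then $A_+(p')\ge cQ(b,B)$. If it is a $-$ gap of $p'$, then $A_-(p)\ge cQ(b,B)$. In particular,
\begin{equation}\label{e:A1}
A_+(p')\ge ce^{-s}\la z\ra^{-5/2}A_+(p),\qquad A_-(p')\le Ce^s\la z\ra^{5/2}A_-(p).
\end{equation}
When $s=0$, the roles of $p$ and $p'$ may be exchanged.
\end{lemma}
\begin{proof}
Put $b'=C(\la z\ra+e^{-s}b)$ and $B'=ce^{-s}B$. If $B'\le b'$, then $B'(b')^{-5/2}\le1$ and there is nothing to prove. Otherwise, Lemma \ref{l:angles} shows that the escaping interval between $b$ and $B$ corresponds, at the other packet, to an interval containing the one between $b'$ and $B'$. By \eqref{e:widths}, the angle corresponding to $B'$ is at most $\theta_h$. So $(b',B')$ is a gap of the other packet.
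\end{proof}

Under a slide by $s$, the quantity $A_+$ can thus decrease, and $A_-$ can increase, by at most a factor of order $e^s$. On the other hand,
\begin{equation}\label{e:A2}
Q(b,B)\ge ce^{3s/2}Bb^{-5/2}\quad\text{if }b\ge e^s\la z\ra .
\end{equation}
So if either supremum comes from a distant gap, then sliding increases $A_+/A_-$ by a factor of order $e^{s/2}$. This is the purpose of the exponent $5/2$, which lies between $2$ and $8/3$.

The next lemma restates Lemma \ref{l:gaps} in these terms.

\begin{lemma}\label{l:alt}
There is $c>0$ with the following property. Given a sequence of packets, a sign $\pm$, and $R\ge1$, one of the following holds along a subsequence.
\begin{enumerate}
\item[(a)] The sets $\cE_\pm(p)$ contain a fixed interval $I$ with $|I|\ge c(R+\operatorname{dist}(0,I))$.
\item[(b)] There are $\pm$ gaps $(b,B)$ with $b\to\infty$ and $Bb^{-5/2}\to\infty$.
\end{enumerate}
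\end{lemma}
\begin{proof}
Apply Lemma \ref{l:gaps}, or its mirror image, with $a=Ra_\pm$. In the coordinate $t_\pm$ it gives an escaping interval at some distance $b$ from $0$, of length at least $cR(1+b/R)^{8/3}$. If $b$ is bounded along a subsequence, we get (a). Otherwise $b\to\infty$. Since the length is at most $2\pi/a_\pm$, we have $b=O(a_\pm^{-3/8})$. Cutting the interval off at $\theta_h/a_\pm$ gives a gap with
\[
Bb^{-5/2}\ge c_R\min\big(b^{1/6},\ \theta_ha_\pm^{-1/16}\big)\to\infty .\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
The uniqueness theorem we need is Beurling's gap theorem \cite[Section VII.A.2]{Ko}. Let $\nu$ be a finite complex measure on $\R$ with no mass on the intervals $(\alpha_i,\alpha_i')$, where $0<\alpha_1<\alpha_1'<\alpha_2<\cdots$ and $\sum(\alpha_i'/\alpha_i-1)^2=\infty$. The theorem says that if $\hat\nu$ vanishes on an interval, then $\nu=0$.

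\begin{lemma}\label{l:beurling}
Let $v\in\cS'(\R)$ and $c>0$. Suppose that $\hat v$ vanishes on an open interval, and that for arbitrarily large $R$ the distribution $v$ vanishes on an interval $I_R$ with $|I_R|\ge c(R+\operatorname{dist}(0,I_R))$. Then $v=0$.
\end{lemma}
\begin{proof}
After reflecting if necessary, $v$ vanishes on a sequence of disjoint intervals $(\alpha_i,(1+c')\alpha_i)$ with $\alpha_i\to\infty$. Let $\hat\psi$ and $\varphi$ be smooth and supported near $0$. Then $(\psi v)*\varphi$ is a Schwartz function which vanishes on slightly smaller intervals, and its Fourier transform vanishes on an interval. By Beurling's theorem it is zero. Let $\psi\to1$ and $\varphi\to\delta_0$.
\end{proof}

We now choose the packet. First we check that the profiles are not all too small. Suppose that $\|v_p\|_n\le\epsilon$ for all packets of type (i). Consider the normal section at a point over $X_{-3/2}$, and a coherent state of width $\sqrt h$ centered near that point. By \eqref{e:move}, its pairing with $u_\Sigma$ is $O(\epsilon)$ up to negligible errors. Since $u$ is microlocally determined by the $u_\Sigma$, and is negligible away from the characteristic set, we get a bound on $\|u\|_{L^2(X_{-3/2})}$. Elliptic regularity then bounds the Cauchy data at some $r_*\in[-2,-7/4]$, and \eqref{e:ode1} bounds $u$ on the rest of $X_1$. The result is
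\[
1=\|u\|_{L^2(X_1)}\le Ch^{-C_2}\epsilon+o(1),
\]
with $C_2$ an absolute constant independent of $n$. Hence $\sup\|v_p\|_n\ge ch^{C_2}$.

Put
\[
W(p)=\max\Big(\frac{A_+(p)}{A_-(p)},\frac{A_-(p)}{A_+(p)}\Big)^2\in[1,h^{-2}].
\]
By Lemma \ref{l:A} with $s=0$, we have $W(p_{0,z})\ge c\la z\ra^{-10}W(p)$. Thus Lemma \ref{l:max} applies with $k=\max(10,C_1,C_2)$. This fixes $n$, hence $n'$, and hence $N_1$, all as absolute constants. We obtain packets $p$ and a limit $v\ne0$, to which Proposition \ref{p:vanish} applies. Passing to a subsequence, and to the mirror image if necessary, we may assume that
\begin{equation}\label{e:dom}
A_+(p)\ge A_-(p).
\end{equation}

\emph{Step 1: the packets $p_{s,z}$ are defined for all fixed $s\ge0$.} By \eqref{e:room}, it is enough to show that $a_-/h^{0.99}\to\infty$. Suppose instead that $a_-=O(h^{0.99})$ along a subsequence. Then $p$ is of type (iii) with $\kappa=O(h^{0.98})$, and Lemma \ref{l:twist} gives $\mu\le Ch^{0.6125}$. The directions with $\mu<0$ escape in backward time. They give a $-$ gap with $b=O(h^{-0.3775})$ and $B\ge c\theta_hh^{-0.99}$, so that $A_-(p)\ge h^{-0.04}$ for small $h$. But $A_+(p)\le1/a_+=O(h^{-0.01})$, contradicting \eqref{e:dom}.

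By \eqref{e:max}, \eqref{e:vanish} and \eqref{e:dom}, the following would imply $\hat v=0$ and is therefore impossible: along some subsequence, for each fixed $s\ge0$ and $z=(0,\xi)$ and for small $h$,
\begin{equation}\label{e:gain}
\frac{A_+(p_{s,z})}{A_-(p_{s,z})}\ge c\la z\ra^{-5/2}e^{s/2}\,\frac{A_+(p)}{A_-(p)} .
\end{equation}

\emph{Step 2: $\hat v$ vanishes on an interval.} By Proposition \ref{p:vanish}, it is enough to show that the sets $\cE_-(p)$ contain a fixed interval along some subsequence. Suppose they do not. Then Lemma \ref{l:alt} gives $A_-(p)\to\infty$ along a subsequence. Fix $s$ and $z$, and let $(b,B)$ be a $-$ gap of $p'=p_{s,z}$. If $b\ge e^s\la z\ra$, then Lemma \ref{l:A} and \eqref{e:A2} give $Bb^{-5/2}\le Ce^{-3s/2}A_-(p)$. If $b\le e^s\la z\ra$, then $B$ is bounded as $h\to0$, for otherwise Lemma \ref{l:angles} would give a fixed interval in $\cE_-(p)$. Hence
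\[
A_-(p')\le Ce^{-3s/2}A_-(p)
\]
for small $h$. With the first inequality in \eqref{e:A1}, this gives \eqref{e:gain}, a contradiction.

\emph{Step 3: no subsequence has $+$ gaps with $b\to\infty$ and $Bb^{-5/2}\ge cA_+(p)$.} If there were such gaps, Lemma \ref{l:A} and \eqref{e:A2} would give $A_+(p_{s,z})\ge ce^{3s/2}A_+(p)$ for small $h$. With the second inequality in \eqref{e:A1}, this again gives \eqref{e:gain}.

\emph{Step 4: $v$ vanishes at infinitely many scales.} Suppose first that $A_+(p)\to\infty$ along a subsequence. Choose gaps with $Bb^{-5/2}\ge A_+(p)/2$. By Step 3, $b$ is bounded, and so $B\to\infty$. By Proposition \ref{p:vanish}, $v$ vanishes on a half line.

Suppose instead that $A_+(p)$ is bounded. Then alternative (b) of Lemma \ref{l:alt} is impossible for the sign $+$, so (a) holds for every $R$. By Proposition \ref{p:vanish}, $v$ vanishes on each of the resulting intervals.

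In both cases, Step 2 and Lemma \ref{l:beurling} give $v=0$. This contradiction proves Proposition \ref{p:apriori}.\qed

\appendix
\section{The reflection coefficient}\label{s:app}

Here we prove Lemma \ref{l:reflect}. The turning point degenerates as $\mu\to0$, but \eqref{e:V} shows that it does so slowly enough for the usual constructions to apply.

\begin{proof}[Proof of Lemma \ref{l:reflect}]
Let $w$ be the real solution which decays as $r\to\infty$. Put $r_*=r_{\mu_*}$ and $\sigma=\mu_*^{1/10}$. By \eqref{e:V} with $\epsilon<1/20$, the function $V^\epsilon$ is Lipschitz, and so $V\le C\mu_*$ for $|r-r_*|\le2\sigma$. The substitutions $r=r_*+\sigma x$ and $\mu=\mu_*+\sigma|V'(r_*)|\nu$ turn the equation into
\[
\tilde h^2\partial_x^2w+(\tilde V(x)-\nu)w=0,\qquad\tilde h=h\sigma^{-3/2}|V'(r_*)|^{-1/2}\le h^{1/2}.
\]
By \eqref{e:V}, we have $|\nu|\le\mu_*^{1/10}$ and $\tilde V(x)+x=O(\mu_*^{1/20})$ in $C^\infty([-2,2])$. This is a bounded family of equations with one simple turning point, and $ww'<0$ to the right of that point. The standard connection formulas \cite[Chapter 11]{Ol} show that near $x=-1$, up to a constant multiple and an $O(\tilde h^\infty)$ error, $w$ is the real part of a WKB solution with phase
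\[
h^{-1}\int_r^{r_\mu}\sqrt{V-\mu}\,dr+\vartheta_0 .
\]
Here $\vartheta_0$ is bounded together with all its $\nu$ derivatives. Each $\mu$ derivative therefore costs at most a factor $\mu_*^{-11/10}$.

It remains to continue this solution across $[-1,r_*-\sigma]$, where $V-\mu\ge c\sigma V$. Put $q_0=\sqrt{V-\mu}\ge c\mu_*^{11/20}$. By \eqref{e:V}, each $r$ derivative of $q_0$ costs at most a factor $C\mu_*^{-1/5}$, and each $\mu$ derivative at most $C\mu_*^{-11/10}$. The terms of the WKB series $\exp\big(ih^{-1}\int\sum h^lq_l\big)$ are defined by
\[
2q_0q_l=iq_{l-1}'-\sum_{0<j<l}q_jq_{l-j}.
\]
By induction, $h^lq_l=O\big(q_0(h\mu_*^{-1/5}/q_0)^l\big)$, with the same costs for derivatives. Since $h\mu_*^{-1/5}/q_0=O(h^{2/5})$, the series can be summed asymptotically, and it solves the equation up to $O(h^\infty)$. By \eqref{e:mono}, it stays within $O(h^\infty)$ of a true solution as $r$ decreases to $-1$.

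The phase of the series comes from the terms with $l$ even. It differs from $h^{-1}\int q_0$ by $O(h\mu_*^{-19/20})=O(1)$, with the same costs for $\mu$ derivatives. Thus $w$ has, at $r=-1$ and up to $O(h^\infty)$, the Cauchy data of a multiple of $e^{-i\Theta/2}w_++e^{i\Theta/2}\overline{w_+}$. Here $\Theta=2S/h+\vartheta$, and $\vartheta^{(k)}=O(\mu_*^{-11k/10})$.
\end{proof}

\end{document}
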